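# Schur and Bogomolov multipliers of almost quadratic exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we construct 4-generator finite $p$-groups of exponent $q\to\infty$ whose Bogomolov multiplier, and hence whose Schur multiplier, has exponent at least $q^{2-o(1)}$. This disproves Moravec's conjecture that $\exp B_0(G)$ divides $\exp G$, and the conjecture of Antony, Komma and Thomas that $\exp M(G)$ divides $p\exp G$. It also shows that Schur's exponent conjecture fails for every prime. The proofs use no machine computation.

## 1. Introduction

Write a finite group as $G=F/\mathcal R$ with $F$ free. Its Schur multiplier and Bogomolov multiplier are

$$M(G)=\frac{F'\cap\mathcal R}{[F,\mathcal R]},\qquad B_0(G)=\frac{F'\cap \mathcal R}{\langle\, [x,y] : x,y\in F,\ [x,y]\in\mathcal R\,\rangle}.\tag{1}$$

The second formula is Moravec's homological form of Bogomolov's invariant [5]. Thus $B_0(G)$ is a quotient of $M(G)$. Four conjectures have been made about the exponents of these groups.

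- **(C1)** $\exp M(G)$ divides $\exp G$. This is attributed to Schur.
- **(C2)** If $G$ is a $p$-group, then $\exp M(G)$ divides $p\exp G$. This is due to Antony, Komma and Thomas; see [9, Conjecture 3].
- **(C3)** $\exp B_0(G)$ divides $\exp G$. This is due to Moravec [6, Conjecture 1.3].
- **(C4)** $\exp M(G)$ divides $(\exp G)^2$. Moravec [6] stated this as a consequence of (C3).

### Previous results

Bayes, Kautsky and Wamsley [1] disproved (C1) with a group of exponent 4. Vaughan-Lee found counterexamples of exponents 5 and 9 [10], and further ones among 2-, 3- and 5-groups [11]. To my knowledge, every previously established counterexample has $p\le5$ and $\exp M(G)=p\exp G$. Vaughan-Lee [11] gave computational evidence, but no proof, that the ratio 4 occurs in exponent 8.

For the Bogomolov multiplier, Saltman's examples [8] give $\exp B_0(G)=\exp G=p$ for odd $p$. Fernández-Alcober and Jezernik [3] constructed groups of maximal class with $\exp B_0(G)$ unbounded, of size about $\sqrt{\exp G}$. Moravec [6] suggested that this might be close to the worst case.

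In the positive direction, $\exp M(G)$ is bounded by some function of $\exp G$ [4]. Conjecture (C3) holds for metabelian groups, 4-Engel groups, groups of exponent 4 and groups of class at most 5 [6]. Most recently, Xing and Zheng [12] proved (C1) for $p$-groups of class at most $2p-2$ with $p$ odd, and (C3) for $p$-groups of class at most $2p-1$.

### New results

**Theorem A.** *Let $p$ be any prime. For every $k\ge3$ there is a 4-generator finite $p$-group $G$ with*

$$\exp G=p^k\qquad\text{and}\qquad \exp M(G)\ \ge\ \exp B_0(G)\ \ge\ p^{\,2k-5\log_2k}.$$

*There are also 4-generator finite $p$-groups $G_1,G_2$ with*

$$\exp G_1=p^7,\quad \exp M(G_1)\ge p^9,\qquad\qquad \exp G_2=p^9,\quad \exp B_0(G_2)\ge p^{10}.$$

**Corollary B.** *Let $p$ be any prime.*

1. *Each of (C1), (C2) and (C3) fails for some finite $p$-group.*
2. *If $c<2$, neither $\exp M(G)$ nor $\exp B_0(G)$ is $O((\exp G)^c)$ on 4-generator finite $p$-groups.*
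3. *For $d\ge2$ and $k\ge 3$, the largest finite $d$-generator group $R(d,p^k)$ of exponent $p^k$ satisfies $\exp M(R(d,p^k))\ge p^{\,k-5\log_2k}$.*

Parts 1 and 2 are immediate. Part 3 follows because $\exp M(G)$ divides $q\cdot\exp M(R(d,q))$ for every finite group $G$ of exponent $q$ [11, Theorem 1 and Corollary 3].

We do not decide (C4), but part 2 shows that its exponent 2 cannot be lowered. We also do not address Havas's conjecture [10] on counterexamples of exponent exactly $p$.

### The method

The starting point is the construction in [3, Section 3]. There, centralizers are made so small that commuting pairs impose almost no relations. The multiplier is then computed on a normal subgroup on which an outside element acts as a root of unity.

We use both ingredients for a different purpose, namely to increase the order of a homology class. Suppose that a class $z$ has order $m$ for a group of exponent $q$.

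- Small centralizers let us construct a conjugation-invariant function $\Theta$ such that $\Theta(z)$ has order $pm$.
- Actions by roots of unity let us write $\Theta(g)=\psi(g^N)$, where $\psi$ is a homomorphism and $N=p^5q^2$.

Then $z$ has order at least $Npm$ for a group of exponent $N$. Iterating drives the ratio $\log m/\log q$ to 2.

As in [1] and [10], our class is the surface relator $[a_1,b_1][a_2,b_2]$. The use of power maps to study multiplier exponents follows Moravec [4]. The crossed homomorphisms below are those of Fox calculus and the Magnus embedding.

### Conventions

Fix a prime $p$. For a group $K$, let $K^n$ be the subgroup generated by the $n$-th powers, and put $\Phi(K)=K'K^p$. A *line* in an elementary abelian $p$-group is a subgroup of order $p$.

A subgroup is *open* if it contains a normal subgroup of $p$-power index. Finite intersections and preimages of open subgroups are open, as are open subgroups of open subgroups.

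Put $\mathbb T=\mathbb Z[1/p]/\mathbb Z$, a divisible group. For a power $n$ of $p$, we identify $\mathbb Z/n$ with $\frac1n\mathbb Z/\mathbb Z\le\mathbb T$. A homomorphism from a finitely generated group to $\mathbb T$ has open kernel.

## 2. Functions given by powers

Let $K$ be a finitely generated group and $N$ a power of $p$. A function $f:K\to\mathbb T$ has **level $N$** if there are an open subgroup $L\ge K^N$ and a homomorphism $\psi:L\to\mathbb T$ such that

$$f(g)=\psi(g^N)\qquad\text{for all }g\in K.$$

The following properties are immediate.

- **(L1)** Sums of functions of level $N$, and their pullbacks along homomorphisms, have level $N$.
- **(L2)** If $f$ has level $N$, then $f(g^j)=jf(g)$ for all integers $j$.
- **(L3)** If $L\ge K^N$ is open and $f$ has level $N_1$ on $L$, then $g\mapsto f(g^N)$ has level $NN_1$ on $K$.
- **(L4)** If $f$ takes values in $\mathbb Z/n$, then after shrinking $L$ we may assume that $\psi$ does too.

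Let $\pi:K\to V$ be a homomorphism to a finite abelian group, written multiplicatively. Let $\mathcal O$ be $\mathbb Z$ or $\mathbb F_p$, and let $\varepsilon:\mathcal O[V]\to\mathcal O$ be the augmentation. A *crossed homomorphism* is a map $c:K\to\mathcal O[V]$ with $c(gh)=c(g)+\pi(g)c(h)$. It restricts to a homomorphism on $\ker\pi$, and it satisfies

$$c(g^n)=\bigl(1+\pi(g)+\dots+\pi(g)^{n-1}\bigr)c(g),\qquad c(gwg^{-1})=\pi(g)c(w)\quad(w\in\ker\pi).\tag{2}$$

If $K$ is free, $c$ can be prescribed arbitrarily on a basis. In that case every homomorphism $K\to\mathcal O$ equals $\varepsilon\circ c$ for some $c$.

Our first lemma singles out one line, at a level that does not depend on the rank.

**Lemma 2.1.** *Let $F$ be a finitely generated free group, let $\pi:F\to A=F/\Phi(F)$ be the projection, and let $1\ne s\in A$. Define $\delta_s:F\to\mathbb F_p$ by $\delta_s(g)=j$ if $\pi(g)=s^j$, and $\delta_s(g)=0$ if $\pi(g)\notin\langle s\rangle$. Then $\delta_s$ has level $p^2$.*

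*Proof.* First let $x_1,\dots,x_p:\Phi(F)\to\mathbb F_p$ be homomorphisms. Since $\Phi(F)$ is free, it has a representation $\rho$ by upper unitriangular $(p+1)\times(p+1)$ matrices over $\mathbb F_p$ with superdiagonal entries $x_1,\dots,x_p$. Then

$$\rho(w)^p=1+(\rho(w)-1)^p=1+x_1(w)\cdots x_p(w)\,E_{1,p+1}.$$

So the product $x_1\cdots x_p$ has level $p$ on $\Phi(F)$. By (L1), so does every homogeneous polynomial of degree $p$ in homomorphisms $\Phi(F)\to\mathbb F_p$.

Choose a homomorphism $\ell:A\to\mathbb F_p$ with $\ell(s)=1$, and put $A_0=\ker\ell$. Choose a crossed homomorphism $c:F\to\mathbb F_p[A]$ with $\varepsilon c=\ell\pi$. For $w\in\Phi(F)$ write

$$c(w)=\sum_{i=0}^{p-1}s^ic_i(w),\qquad c_i(w)\in\mathbb F_p[A_0].$$

Each $c_i$ is a homomorphism. Let $P(w)$ be the coefficient of the identity in $c_1(w)c_0(w)^{p-1}$. By the first paragraph, $P$ has level $p$. Hence $f(g)=P(g^p)$ has level $p^2$ on $F$, by (L3).

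We show that $f=\delta_s$. Put $v=\pi(g)$ and $\nu=1+v+\dots+v^{p-1}$, so that $c(g^p)=\nu c(g)$. Abbreviate $c_i(g^p)$ to $c_i$.

If $\ell(v)=0$, then each $c_i$ lies in $\nu\,\mathbb F_p[A_0]$. Since $\nu^2=p\nu=0$, we get $f(g)=0=\delta_s(g)$.

If $\ell(v)=1$, write $v=su$ with $u\in A_0$. From $v\,c(g^p)=c(g^p)$ we obtain $c_1=uc_0$. The ring map $\mathbb F_p[A]\to\mathbb F_p[\langle s\rangle]$ that sends $A_0$ to $1$ sends $c(g^p)$ to $1+s+\dots+s^{p-1}$, because $\varepsilon(c(g))=1$. Thus $\varepsilon(c_0)=1$. As $A_0$ is elementary abelian, $c_0^p=\varepsilon(c_0)=1$. Therefore

$$c_1c_0^{p-1}=u.$$

So $f(g)=1$ if $v=s$, and $f(g)=0$ otherwise, as required.

If $\ell(v)$ is any other nonzero value, replace $g$ by a suitable power prime to $p$ and use (L2). ∎

The next lemma turns a distinction modulo $p$ into one modulo $n$.

**Lemma 2.2.** *Let $F$ be a finitely generated free group and $n>1$ a power of $p$. Let $\xi,\eta:F\to\mathbb F_p$ and $\lambda:F\to\mathbb Z$ be homomorphisms. There is a function $f:F\to\mathbb Z/n$ of level $n$ such that*

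$$f(g)=\begin{cases}0&\text{if }\eta(g)\ne0,\\ \lambda(g)\bmod n&\text{if }\eta(g)=0\text{ and }\xi(g)\ne0.\end{cases}$$

*Proof.* Lift $(\xi,\eta)$ to a homomorphism $\pi:F\to V=(\mathbb Z/n)^2$. Choose a crossed homomorphism $c:F\to\mathbb Z[V]$ with $\varepsilon c=\lambda$.

Let $\chi_0$ be the character $(v_1,v_2)\mapsto\zeta^{v_2}$ of $V$, where $\zeta$ is a primitive complex $p$-th root of unity. Let $X$ be the set of complex characters of $V$ that have $\chi_0$ as a power. This set is Galois-stable, so

$$\tau=-\sum_{\chi\in X}\chi$$

is an additive map $\mathbb Z[V]\to\mathbb Z$.

For $g\in F$, put $v=\pi(g)$, and let $v^\perp$ be the group of characters trivial on $v$. By (2),

$$\tau(c(g^n))=n\,t(g),\qquad\text{where}\quad t(g)=-\sum_{\chi\in X\cap v^\perp}\chi(c(g)).$$

The set $X\cap v^\perp$ is also Galois-stable, so $t(g)\in\mathbb Z$. Hence the open subgroup

$$L=\{w\in\ker\pi : n\text{ divides }\tau(c(w))\}$$

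contains $F^n$. The map $\tau c/n$ is a homomorphism $L\to\mathbb Z$, so $f=t\bmod n$ has level $n$.

If $\eta(g)\ne0$, then $\chi_0(v)\ne1$. So $X\cap v^\perp$ is empty and $t(g)=0$.

If $\eta(g)=0$ and $\xi(g)\ne0$, then $v^\perp$ is cyclic of order $n$ and contains $\chi_0$. So $X\cap v^\perp=v^\perp\setminus\{1\}$, and

$$t(g)=\lambda(g)-\sum_{\chi\in v^\perp}\chi(c(g)).$$

By orthogonality of characters, the last sum is divisible by $n$. ∎

For $n=p$, this calculation takes place in $\mathbb Z[\zeta]\rtimes\langle\zeta\rangle$, the cyclotomic model for groups of maximal class used in [3].

**Proposition 2.3.** *Let $F$ be a finitely generated free group and $n>1$ a power of $p$. For each line $\alpha$ in $F/\Phi(F)$, let $\lambda_\alpha:F\to\mathbb Z/n$ be a homomorphism. There is a function $f:F\to\mathbb Z/n$ of level $p^2n$ such that $f(g)=\lambda_\alpha(g)$ whenever the image of $g$ generates $\alpha$.*

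*Proof.* By (L1), we may assume that $\lambda_\alpha=0$ for all lines except one, say $\langle s\rangle$. Lift $\lambda_{\langle s\rangle}$ to a homomorphism $\lambda:F\to\mathbb Z$. Let $t$ run through a set containing one generator of each other line.

By Lemma 2.1 and (L4), there are an open subgroup $L\ge F^{p^2}$ and homomorphisms $\xi,\eta:L\to\mathbb F_p$ with

$$\xi(g^{p^2})=\delta_s(g),\qquad \eta(g^{p^2})=\sum_t\delta_t(g).$$

We may assume $L\le F'F^{p^2}$, so that $\lambda/p^2$ is integer-valued on $L$.

Apply Lemma 2.2 to the free group $L$ and the homomorphisms $\xi,\eta,\lambda/p^2$, obtaining a function $f_1$. Then $f(g)=f_1(g^{p^2})$ has the required values, and it has level $p^2n$ by (L3). ∎

## 3. Surface groups

A *surface group* here is the fundamental group $S$ of a closed orientable surface of genus $h\ge2$. We use the following standard facts.

- The abelianization of $S$ is $\mathbb Z^{2h}$. A subgroup of finite index $I$ is a surface group of genus $I(h-1)+1$.
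- The cup product is a unimodular alternating form $x\cdot y$ on $\operatorname{Hom}(S,\mathbb Z)$, and hence on $\operatorname{Hom}(S,\mathbb Z/n)$. Restriction to a subgroup of index $I$ multiplies this form by $I$.
- Every element of $\operatorname{Sp}_{2h}(\mathbb Z)$ is induced by an automorphism of $S$ [2, Theorem 6.4]. The map $\operatorname{Sp}_{2h}(\mathbb Z)\to\operatorname{Sp}_{2h}(\mathbb Z/n)$ is onto [7].

**Lemma 3.1.** *Let $S$ be a surface group and $n>1$ a power of $p$. Let $x_1,\dots,x_d\in\operatorname{Hom}(S,\mathbb Z/n)$ be linearly independent modulo $p$, with $x_i\cdot x_j=0$ for all $i,j$. Then $(x_1,\dots,x_d)$ factors as*

$$S\to F_d\to F_d/F_d'F_d^n=(\mathbb Z/n)^d,$$

*where $F_d$ is free of rank $d$.*

*Proof.* Over the local ring $\mathbb Z/n$, the $x_i$ extend to a symplectic basis. By the last fact above, there are standard generators $a_1,b_1,\dots,a_h,b_h$ of $S$ such that $x_i$ is $1$ on $a_i$ and $0$ on the other generators. Send $a_1,\dots,a_d$ to a basis of $F_d$, and the remaining generators to $1$. ∎

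**Proposition 3.2.** *Let $S$ be a surface group of genus $h$, and let $n>1$ divide $p^{2h-2}$. For each line $\alpha$ in $S/\Phi(S)$, let $\lambda_\alpha:S\to\mathbb Z/n$ be a homomorphism. There is a function $f:S\to\mathbb Z/n$ of level $p^3n$ such that $f(g)=\lambda_\alpha(g)$ whenever the image of $g$ generates $\alpha$.*

*Proof.* Let $x_1,\dots,x_{2h}$ be a basis of $\operatorname{Hom}(S,\mathbb Z)$. On $\Phi(S)$, the homomorphisms $y_i=x_i/p$ are integer-valued. They are independent modulo $p$, since $y_i(g^p)=x_i(g)$. As $\Phi(S)$ has index $p^{2h}$,

$$y_i\cdot y_j=p^{2h-2}\,(x_i\cdot x_j)\equiv0\pmod n.$$

Lemma 3.1 gives a homomorphism $\theta:\Phi(S)\to F=F_{2h}$ that induces the $y_i$ modulo $n$. Use the $x_i$ to identify

$$S/S'S^n=(\mathbb Z/n)^{2h}=F/F'F^n.$$

Then $g$ and $\theta(g^p)$ have the same image in this group. Transport the lines and the $\lambda_\alpha$ to $F$, and let $f_1$ be the function given by Proposition 2.3. Take $f(g)=f_1(\theta(g^p))$, which has level $p^3n$ by (L1) and (L3). ∎

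We now produce small centralizers. Let $\Gamma$ be a surface group, $R$ an open normal subgroup, and $S=\Phi(R)$. The $p$-group $\Gamma/S$ acts on $S/\Phi(S)$ by conjugation. For $g\in\Gamma\setminus S$, let $o(g)$ be the order of $gS$, and put

$$\alpha(g)=\bigl\langle g^{o(g)}\Phi(S)\bigr\rangle\le S/\Phi(S).$$

Clearly $g$ stabilizes $\alpha(g)$, and $\alpha(\gamma g\gamma^{-1})=\gamma\,\alpha(g)$ for $\gamma\in\Gamma$.

**Lemma 3.3.** *For every $g\in\Gamma\setminus S$, the subgroup $\alpha(g)$ is a line, and its stabilizer in $\Gamma/S$ is cyclic.*

*Proof.* **Step 1.** *If $S\le K\le\Gamma$ and $KR/R$ needs $d$ generators, then $(K\cap R)/S$ has rank at least $d$.*

Write $(KR/R)^{\rm ab}=\mathbb Z^d/\Lambda$, where $\Lambda\le p\mathbb Z^d$. Since $(KR)^{\rm ab}$ is free abelian, the map $KR\to\mathbb Z^d/\Lambda$ lifts to $\sigma:KR\to\mathbb Z^d$. We have $\sigma(R)\le\Lambda$, and so $\sigma(S)\le p\Lambda$.

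The induced map from $K$ to the finite $p$-group $\mathbb Z^d/p\Lambda$ is onto, because it is onto modulo $p$. The preimage of $\Lambda/p\Lambda$ is $K'(K\cap R)$, and $K'$ maps trivially. Hence $(K\cap R)/S$ maps onto $\Lambda/p\Lambda\cong\mathbb F_p^d$.

In particular, *every nontrivial cyclic subgroup of $\Gamma/S$ meets $R/S$ nontrivially.*

**Step 2.** *If $r,t\in R$ are independent in $R/S$, then $r^p$ and $tr^pt^{-1}$ are distinct modulo $\Phi(S)$.*

Let $W=\operatorname{Hom}(R,\mathbb F_p)$, which has dimension at least 4. At least $p^2$ elements $x\in W$ satisfy $x(r)=1$ and $x(t)=0$, and all of them are nonzero. Only $p^2-1$ nonzero elements $x$ have the property that $y\mapsto x\cdot y$ is a linear combination of the evaluations at $r$ and $t$. So we can choose first $x$ and then $y$ with

$$x(r)=1,\quad x(t)=0,\quad y(r)=0,\quad y(t)=1,\quad x\cdot y=0.$$

By Lemma 3.1, the map $\pi=(x,y):R\to V=C_p\times C_p$ factors through a free group. Hence there is a crossed homomorphism $c:R\to\mathbb F_p[V]$ with $\varepsilon c=x$. Its restriction to $S$ is a homomorphism that kills $\Phi(S)$. By (2),

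$$c(tr^pt^{-1})-c(r^p)=(\pi(t)-1)\bigl(1+\pi(r)+\dots+\pi(r)^{p-1}\bigr)\,c(r).$$

The product of the first two factors is nonzero. The element $c(r)$ has augmentation 1, so it is a unit of the local ring $\mathbb F_p[V]$. The right side is therefore nonzero.

**Step 3.** Let $g\notin S$ and put $r=g^{o(g)/p}$. By Step 1, $r\in R\setminus S$. Applying Step 2 with any $t$ independent of $r$ shows that $r^p\notin\Phi(S)$. So $\alpha(g)$ is a line.

Let $K/S$ be its stabilizer. A $p$-group that stabilizes a line fixes it pointwise, so Step 2 gives $(K\cap R)/S=\langle rS\rangle$. By Step 1, $KR/R$ is cyclic.

If $KR/R$ is trivial, then $K/S=\langle rS\rangle$. Otherwise, choose $w\in K$ mapping to a generator of $KR/R$. By Step 1, $\langle wS\rangle$ meets $R/S$ nontrivially, so it contains $\langle rS\rangle$. Hence $K/S=\langle wS\rangle$. ∎

## 4. Increasing the order of the surface relator

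From now on, $\Gamma$ is the surface group of genus 2. Let

$$\widetilde\Gamma=\langle a_1,b_1,a_2,b_2\mid z:=[a_1,b_1][a_2,b_2]\text{ is central}\rangle$$

be its central extension by $\langle z\rangle\cong\mathbb Z$ of Euler number $\pm1$. For $K\le\Gamma$, write $\widetilde K$ for its preimage in $\widetilde\Gamma$. A homomorphism defined on a normal subgroup of $\widetilde\Gamma$ is *invariant* if it is unchanged under conjugation by $\widetilde\Gamma$.

If $K$ has finite index $I$, the extension $\widetilde K\to K$ has Euler number $\pm I$. So $\widetilde K^{\rm ab}$ is the direct sum of a free abelian group and a cyclic group of order $I$ generated by $z$. This gives the first of the following two facts.

- **(E1)** Let $\phi:\widetilde K\to\mathbb T$ be a homomorphism, with $|\Gamma:K|=I$. Then $I\phi(z)=0$. If $N$ is a power of $p$ and $t\in\mathbb T$ satisfies $Nt=\phi(z)$ and $It=0$, there is a homomorphism $\psi:\widetilde K\to\mathbb T$ with $N\psi=\phi$ and $\psi(z)=t$.
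- **(E2)** Let $R\trianglelefteq\Gamma$, let $\phi:\widetilde R\to\mathbb T$ be invariant, and let $K/R\le\Gamma/R$ be cyclic. Then $\phi$ extends to a homomorphism $\widetilde K\to\mathbb T$.

For (E2), note that $\widetilde K/\ker\phi$ is central-by-cyclic, hence abelian, and that $\mathbb T$ is divisible.

**Definition.** Let $q,m>1$ be powers of $p$. A **$(q,m)$-datum** is a pair $(R,\phi)$ in which

- $R$ is an open normal subgroup of $\Gamma$ with $\Gamma^q\le R\le\Gamma'\Gamma^q$, and
- $\phi:\widetilde R\to\mathbb T$ is an invariant homomorphism with $\phi(z)=1/m$.

In this situation $\Gamma/R$ is a 4-generator finite $p$-group of exponent exactly $q$ and order at least $q^4$.

A $(p,p)$-datum exists. Send $a_1,b_1$ to the standard generators of the Heisenberg group over $\mathbb F_p$, and send $a_2,b_2$ to $1$. With $R=\Phi(\Gamma)$, the group $\widetilde R$ maps onto the centre, and $z$ maps to a generator of the centre.

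**Lemma 4.1.** *Let $(R,\phi)$ be a $(q,m)$-datum, and put $S=\Phi(R)$. Then $qm$ divides $|\Gamma:R|$, and there is a $(pq,pm)$-datum of the form $(S,\phi_1)$.*

*Proof.* Choose $K/R$ cyclic of order $q$. By (E2) and (E1), $m$ divides $|\Gamma:K|$. This is the first assertion.

In particular, $pm$ divides $|\Gamma:R|$. By (E1), there is a homomorphism $\psi:\widetilde R\to\mathbb T$ with $p\psi=\phi$ and $\psi(z)=1/(pm)$. The difference between $\psi$ and any of its conjugates is annihilated by $p$ and vanishes on $z$. It therefore vanishes on $\widetilde S$. So $\phi_1=\psi|_{\widetilde S}$ is invariant. Finally, $\Gamma^{pq}\le S\le\Gamma'\Gamma^{pq}$. ∎

The following is the main step.

**Theorem 4.2.** *If a $(q,m)$-datum exists, then a $(p^5q^2,\ p^6q^2m)$-datum exists.*

*Proof.* Let $(R,\phi)$ be a $(q,m)$-datum, and let $(S,\phi_1)$ be as in Lemma 4.1. Put

$$n=pq,\qquad m_1=pm,\qquad N=p^3n^2=p^5q^2.$$

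We must construct an $(N,Nm_1)$-datum. For $g\in\widetilde\Gamma\setminus\widetilde S$, define $o(g)$ and $\alpha(g)$ through the image $\bar g\in\Gamma$. Let $\mathcal A$ be the set of all the lines $\alpha(g)$. For $\alpha\in\mathcal A$, let $K_\alpha\le\Gamma$ be its stabilizer. By Lemma 3.3, $K_\alpha/S$ is cyclic, so its order divides $n$.

**Step 1: index estimates.** Put $I=|\Gamma:R|\ge q^4\ge 16$. Since $R$ has genus $I+1$, we have $|\Gamma:S|=Ip^{2I+2}$. Using $qm\le I$ and $q\le p^I$, we get

$$Nm_1=p^6q^2m\le Ip^{I+6}\le|\Gamma:S|.$$

All these numbers are powers of $p$. Hence

$$Nm_1\text{ divides }|\Gamma:S|,\qquad nm_1\text{ divides }|\Gamma:K_\alpha|\quad(\alpha\in\mathcal A).\tag{3}$$

The genus $h$ of $S$ satisfies $2h-2=2|\Gamma:S|$, so $n$ divides $p^{2h-2}$.

**Step 2: a class function.** For one $\alpha$ in each $\Gamma$-orbit on $\mathcal A$, use (E2) to extend $\phi_1$ to a homomorphism $\phi_\alpha:\widetilde K_\alpha\to\mathbb T$. Define the remaining extensions by

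$$\phi_{\gamma\alpha}(\gamma g\gamma^{-1})=\phi_\alpha(g)\qquad(\gamma\in\widetilde\Gamma,\ g\in\widetilde K_\alpha).$$

This is well defined, because the stabilizer of $\alpha$ in $\widetilde\Gamma$ is $\widetilde K_\alpha$, and $\phi_\alpha$ is unchanged by inner automorphisms of $\widetilde K_\alpha$. Each of these maps extends $\phi_1$, because $\phi_1$ is invariant. Define

$$\Theta(g)=\begin{cases}\phi_1(g)&\text{if }g\in\widetilde S,\\ \phi_{\alpha(g)}(g)&\text{if }g\notin\widetilde S.\end{cases}$$

Then $\Theta$ is constant on the conjugacy classes of $\widetilde\Gamma$, and $\Theta(z)=1/m_1$.

**Step 3: $\Theta$ has level $N$.** By (3) and (E1), there are homomorphisms $\psi_0:\widetilde S\to\mathbb T$ and $\psi_\alpha:\widetilde K_\alpha\to\mathbb T$ with

$$N\psi_0=\phi_1,\quad \psi_0(z)=\frac1{Nm_1},\qquad n\psi_\alpha=\phi_\alpha,\quad\psi_\alpha(z)=\frac1{nm_1}.$$

For $\alpha\in\mathcal A$, put

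$$\lambda_\alpha=\psi_\alpha|_{\widetilde S}-(N/n)\psi_0.$$

This homomorphism vanishes on $z$ and is annihilated by $n$. So it is a homomorphism $S\to\mathbb Z/n$. For lines outside $\mathcal A$, put $\lambda_\alpha=0$.

Let $f:S\to\mathbb Z/n$ be the function of level $p^3n$ given by Proposition 3.2. We claim that

$$\Theta(g)=\psi_0(g^N)+f(\bar g^{\,n})\qquad\text{for all }g\in\widetilde\Gamma.\tag{4}$$

If $g\in\widetilde S$, then $\psi_0(g^N)=\phi_1(g)$ and $f(\bar g^{\,n})=nf(\bar g)=0$, so (4) holds.

If $g\notin\widetilde S$, put $o=o(g)$ and $\alpha=\alpha(g)$. Then $o$ divides $n$, and the image of $\bar g^{\,o}$ generates $\alpha$. By (L2),

$$f(\bar g^{\,n})=\frac no f(\bar g^{\,o})=\lambda_\alpha(g^n)=\psi_\alpha(g^n)-\psi_0(g^N)=\phi_\alpha(g)-\psi_0(g^N).$$

This proves (4).

The first term on the right of (4) has level $N$ by definition. The second has level $n\cdot p^3n=N$, by (L3) and (L1). Hence $\Theta$ has level $N$.

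**Step 4: the new datum.** Write $\Theta(g)=\psi(g^N)$, where $\psi$ is a homomorphism on an open subgroup containing $\widetilde\Gamma^N$. Choose an open normal subgroup $D$ of $\widetilde\Gamma$ contained in both $\ker\psi$ and $\widetilde\Gamma'\widetilde\Gamma^N$. Restrict $\psi$ to the normal subgroup $B=D\widetilde\Gamma^N$.

This restriction is invariant. Indeed, $B$ is generated by $D$ and the $N$-th powers, $\psi$ vanishes on $D$, and

$$\psi(\gamma g^N\gamma^{-1})=\Theta(\gamma g\gamma^{-1})=\Theta(g)=\psi(g^N).$$

Consequently, $B\langle z\rangle$ is central in $\widetilde\Gamma$ modulo $\ker(\psi|_B)$. Since $\mathbb T$ is divisible, $\psi|_B$ extends to an invariant homomorphism $\phi^*$ on $B\langle z\rangle$.

We have $N\phi^*(z)=\Theta(z)=1/m_1$, so $\phi^*(z)$ has order $Nm_1$. After multiplying $\phi^*$ by an integer prime to $p$, we may assume that $\phi^*(z)=1/(Nm_1)$. The image of $B$ in $\Gamma$, together with $\phi^*$, is an $(N,Nm_1)$-datum. ∎

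## 5. Proof of Theorem A

**Lemma 5.1.** *If a $(q,m)$-datum exists, there are 4-generator finite $p$-groups $G_1,G_2$ with*

$$\exp G_1=q,\quad\exp M(G_1)\ge m,\qquad\qquad\exp G_2=p^2q,\quad\exp B_0(G_2)\ge pm.$$

*Proof.* Let $(R,\phi)$ be the datum. Let $F$ be free on $a_1,b_1,a_2,b_2$, and put $\omega=[a_1,b_1][a_2,b_2]\in F'$.

Take $G_1=\Gamma/R=F/\mathcal R_1$. The pullback of $\phi$ to $\mathcal R_1$ kills $[F,\mathcal R_1]$ and sends $\omega$ to $1/m$. By (1), $\omega$ has order at least $m$ in $M(G_1)$.

Let $(S,\phi_1)$ be as in Lemma 4.1, and take $G_2=\Gamma/\Phi(S)=F/\mathcal R_2$. Since $\Gamma^{p^2q}\le\Phi(S)\le\Gamma'\Gamma^{p^2q}$, this group has exponent $p^2q$.

Suppose that $x,y\in\widetilde\Gamma$ have commuting images in $G_2$. We show that $\phi_1([x,y])=0$. If $x\in\widetilde S$, this follows from invariance. Otherwise both $x$ and $y$ stabilize $\alpha(x)$. By Lemma 3.3 and (E2), $\phi_1$ then extends to a homomorphism on a subgroup containing $x$ and $y$, so again $\phi_1([x,y])=0$.

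Thus the pullback of $\phi_1$ to $\mathcal R_2$ kills every commutator lying in $\mathcal R_2$, and it sends $\omega$ to $1/(pm)$. By (1), $\omega$ has order at least $pm$ in $B_0(G_2)$. ∎

Define $\beta(k)=k$ for $1\le k\le6$, and for $k\ge1$ put

$$\beta(2k+5)=\beta(k)+2k+6,\qquad\beta(2k+6)=\beta(k)+2k+7.$$

Starting from the $(p,p)$-datum, Lemma 4.1 and Theorem 4.2 give a $(p^k,p^{\beta(k)})$-datum for every $k\ge1$.

Put $\Delta(k)=2k-\beta(k)$. Then $\Delta(2k+5)=\Delta(k)+4$ and $\Delta(2k+6)=\Delta(k)+5$. We claim that

$$\Delta(k)+3\le5\log_2(k+2)\qquad(k\ge1).$$

This is clear for $k\le6$, where $\Delta(k)=k$. Passing from $k$ to $2k+5$ or $2k+6$ raises the left side by at most 5. It at least doubles $k+2$, and so raises the right side by at least 5. The claim follows by induction.

For $k\ge3$, apply Lemma 5.1 to the $(p^{k-2},p^{\beta(k-2)})$-datum. We obtain a 4-generator finite $p$-group $G$ of exponent $p^k$ with

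$$\log_p\exp B_0(G)\ \ge\ \beta(k-2)+1\ =\ 2k-\bigl(\Delta(k-2)+3\bigr)\ \ge\ 2k-5\log_2k.$$

Finally, $\beta(7)=9$. Applying Lemma 5.1 to the $(p^7,p^9)$-datum gives the groups $G_1$ and $G_2$ of Theorem A. ∎

## References

1. A. J. Bayes, J. Kautsky and J. W. Wamsley, *Computation in nilpotent groups (application)*, Lecture Notes in Math. 372, Springer, 1974, 82–89.
2. B. Farb and D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.
3. G. A. Fernández-Alcober and U. Jezernik, *Bogomolov multipliers of $p$-groups of maximal class*, arXiv, September 2016.
4. P. Moravec, *Schur multipliers and power endomorphisms of groups*, J. Algebra 308 (2007), 12–25.
5. P. Moravec, *Unramified Brauer groups of finite and infinite groups*, Amer. J. Math. 134 (2012), 1679–1704.
6. P. Moravec, *On the exponent of Bogomolov multipliers*, J. Group Theory 22 (2019); arXiv:1802.08877.
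7. M. Newman and J. R. Smart, *Symplectic modulary groups*, Acta Arith. 9 (1964), 83–89.
8. D. J. Saltman, *Noether's problem over an algebraically closed field*, Invent. Math. 77 (1984), 71–84.
9. V. Z. Thomas, *On Schur's exponent conjecture and its relation to Noether's rationality problem*, arXiv:2007.03476.
10. M. Vaughan-Lee, *Schur's exponent conjecture — counterexamples of exponent 5 and exponent 9*, arXiv:2008.06848.
11. M. Vaughan-Lee, *Schur's exponent conjecture II*, arXiv:2111.11098.
12. Z. Xing and S. Zheng, *Schur multiplier exponents of finite $p$-groups: bounds and critical-class phenomena*, arXiv:2611.11865.
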